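\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frt}{\mathfrak t}
\newcommand{\frc}{\mathfrak c}
\newcommand{\frC}{\mathfrak C}
\newcommand{\frY}{\mathfrak Y}
\newcommand{\frn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\upH}{\mathrm H}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SO}{\mathbf{SO}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
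\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{thc}{Theorem C}
\theoremstyle{definition}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{section}

\title[Orbital $L$-functions for reductive groups]{Orbital $L$-functions for reductive groups:\\ a Macdonald formula for the Hitchin fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a zeta function to each integral characteristic polynomial of a reductive group of any type. It satisfies a functional equation, its value at $s=1$ is a stable orbital integral, its $n$-th coefficient depends only on an $n$-jet, and its mean value is a product over the degrees of the Weyl group. The proofs rest on a Macdonald formula for the perverse cohomology sheaves of the stable Hitchin complex. We then carry out Poisson summation on the Steinberg--Hitchin base of every split simply-connected group over a function field of characteristic greater than twice the Coxeter number, and extract the trivial representation from the zero frequency. The same holds over number fields in types $B,C,D,G_2$, and in all types under Artin's conjecture.
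\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Global Springer theory is concerned with the direct image of the constant sheaf under the Hitchin fibration. One symmetry of this complex, studied in \cite[Sec. 5 and App. A]{GSII}, is the cap product by the homology of the Picard stack, whose stable part is an exterior algebra. By Ng\^o's support theorem \cite{Ngo}, the stable part of the complex has a matching shape: its perverse cohomology sheaves are the middle extensions of the exterior powers of one local system. The trace of Frobenius on a stalk is, up to a global factor, a product of stable orbital integrals. In this paper we keep track of the perverse degree in that trace. We show that it remains an Euler product, we study the local factors for all reductive groups, and we apply them to the trace formula.

We fix a connected reductive group $G$ of rank $r$ over $k=\mathbb F_q$. We assume that $p=\mathrm{char}(k)>2h$, where $h$ is the largest Coxeter number of a simple factor. Let $T$ be a maximal torus of a Borel subgroup over $k$, with roots $\Phi$ and Weyl group $W$, and put $V_T=\mathbb X_*(T)\otimes\Ql$. Choose homogeneous generators of $(\Sym V_T)^W$ which are eigenvectors of the geometric Frobenius $\Fr$, with degrees $d_i$ and eigenvalues $\epsilon_i$. Let $\chi:\frg\to\frc=\frt/W$ be the Chevalley map and $\Delta$ the discriminant. The cocharacters of centralizers form a self-dual local system $V$ of rank $r$ on $\frc^{\rs}=\{\Delta\ne0\}$. We fix an isomorphism $\Ql\cong\mathbb C$. Traces on complexes are alternating traces.

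Let $F=k((\varpi))$ and $\cO=k[[\varpi]]$. We call $a\in\frc(\cO)$ {\em regular} if $\Delta(a)\neq0$. It then defines a torus $T_a$ over $F$ and a tame Galois representation $V_a$. With $I$ the inertia group, put
\begin{gather*}
d(a)=\val\Delta(a),\qquad c(a)=r-\dim V_a^I,\qquad \delta(a)=\tfrac12\bigl(d(a)-c(a)\bigr),\\
L_a(t)=\det(1-t\Fr\,|\,V_a^I)^{-1}.
\end{gather*}
The integer $\delta(a)$ is the dimension of the affine Springer fiber. Let $\SO_a$ be the stable orbital integral of $\mathbf 1_{\frg(\cO)}$ at $a$, for the measures giving volume $1$ to $G(\cO)$ and to the parahoric subgroup of $T_a(F)$. We give $\frc(\cO)$ the Haar measure $da$ of volume $1$.

\subsection{Main results}

\subsubsection{Orbital zeta functions}
Consider the space of pairs consisting of an effective divisor of degree $n$ on $\bA^1$ and a map from this divisor to $\frc$. The $n$-th symmetric power of $V$ is a local system on an open subset of this space. Let $K_n$ be its middle extension. For $a\in\frc(\cO)$, let $z_n(a)$ be the trace of Frobenius on the stalk of $K_n$ at $(n\cdot0,\ a\bmod\varpi^n)$, and put
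\[
Z_a(t)=\sum_{n\ge0}z_n(a)t^n .
\]

\begin{tha}[See Th. \ref{th:fe}, Th. \ref{th:mean} and Cor. \ref{c:zero}]
\begin{enumerate}
\item[]
\item The coefficient $z_n(a)$ is an integer, and depends only on $a\bmod\varpi^n$.
\item For regular $a$, the quotient $P_a(t)=Z_a(t)/L_a(t)$ is a polynomial of degree $2\delta(a)$, and
\[
P_a(t)=(qt^2)^{\delta(a)}P_a(1/qt).
\]
\item For regular $a$, we have $P_a(1)=q^{\delta(a)}P_a(q^{-1})=\SO_a$.
\item We have $\int_{\frc(\cO)}Z_a(t)\,da=\prod_{i=1}^r(1-\epsilon_it^{d_i})^{-1}$.
\item If $G$ is split, then $Z_0(t)=\prod_{i=1}^r(1-q^{d_i-1}t^{d_i})^{-1}$.
\end{enumerate}
\end{tha}

There is a version for split simply-connected groups in place of Lie algebras (Th. \ref{th:group}). There the mean value is
\begin{equation}\label{eq:groupmean}
\prod_{i=1}^r\frac{1-q^{-1}t^{d_i-1}}{1-t^{d_i}}.
\end{equation}
For split groups, both versions carry over to $p$-adic fields with $p$ large (Th. \ref{th:padic}). The $p$-adic series is obtained by transfer and involves a choice; we do not prove that it is independent of that choice.

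For $\GL_2$, series of this kind go back to Zagier \cite{Zag}. For $\GL_n$, Yun \cite{YunZ} proved (2) and (3) for the series counting ideals in an order. Arthur \cite{Art} proposed Yun's series as the tool for extending Beyond Endoscopy to higher rank, and we borrow from him the name orbital $L$-function. Cai and Cui \cite{CC} recently treated stable orbital integrals of unitary groups, and raised the question for other reductive groups. These constructions go through orders in \'etale algebras, and we know of no earlier one for exceptional groups. The mean value \eqref{eq:groupmean} was found for $\GL_2$ by Altu\u g \cite{Alt} and for $\GL_3$ by Deng and Espinosa \cite{DE}. With $t=q^{-s}$, the two mean values have the shapes of the Macdonald--Mehta integral and of Macdonald's constant term identity.

\subsubsection{The Macdonald formula}
Let $G$ be semisimple. Let $X$ be a smooth projective geometrically connected curve over $k$, with symmetric powers $X_n$, and let $D$ be twice a divisor on $X$. Let $\cA_N$ be the open subset of the Hitchin base for $D$ where the discriminant has at least $|\Phi|\deg D-N$ distinct zeros, and finitely many. Let $f:\cM\to\cA_N$ be the Hitchin fibration. Evaluation on divisors pulls $K_n$ back to a complex $\cK_n$ on $X_n\times\cA_N$. Let $\pi_n$ be the projection to $\cA_N$.

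\begin{thb}[See Th. \ref{th:mac} and Cor. \ref{c:euler}]
Suppose $\deg D$ is large in terms of $N$. Then, with $e=n+\dim\cA_N$,
\[
{}^p\upH^{e}(\bR f_*\Ql)_{\st}[-e]\cong\bR\pi_{n*}\cK_n .
\]
Consequently, for $a\in\cA_N(k)$, the perverse filtration $P$ on the stable cohomology of the Hitchin fiber satisfies
\[
\sum_nt^n\Tr\bigl(\Fr,\mathrm{Gr}^P_n\upH^*(\cM_a)_{\st}\bigr)=\prod_{x\in|X|}Z_{a,x}(t^{\deg x}).
\]
\end{thb}

For $\GL_n$, the corresponding formula is due to Maulik and Yun \cite{MY} and to Migliorini and Shende \cite{MS}. It uses Hilbert schemes of points on spectral curves, which $\cK_n$ replaces here. Yun \cite{YunP} has asked whether perverse filtrations coming from a globalization depend on the global data. Th. B shows that the Frobenius traces on the graded pieces are local, for the stable cohomology without level structure.

\subsubsection{Poisson summation}
Frenkel, Langlands and Ng\^o \cite{FLN} proposed to apply Poisson summation to the stable elliptic terms of the trace formula, which are indexed by rational points of the Steinberg--Hitchin base $\frC=T/W\cong\bA^r$. The trivial representation should then appear in the zero frequency. This was carried out for $\GL_2$ in \cite{Alt} and for $\GL_3$ in \cite{DE}. Th. A supplies the local input in every type.

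In the next statement $G$ is split, semisimple and simply-connected over a global field $F$ with adeles $\mathbf A$. We assume one of the following.
\begin{itemize}
\item $F$ is a function field of characteristic $>2h$.
\item $F$ is a number field, and the completed Artin $L$-function of $V_a$ is entire for every regular elliptic $a\in\frC(F)$. This holds if all simple factors of $G$ have type $B$, $C$, $D$ or $G_2$.
\end{itemize}

\begin{thc}[See Th. \ref{th:poisson}]
Let $S$ be a large enough finite set of places, and let $\varphi=\varphi_S\otimes\mathbf 1_{G(\widehat\cO^S)}$ with $\varphi_S\in C_c^\infty(G(F_S))$. There are explicit Schwartz--Bruhat functions $\Psi_i$ on $\frC(\mathbf A)$ such that $\SO_a(\varphi)=\sum_i\Psi_i(a)$ for every regular elliptic $a$, and
\[
\sum_{a\textup{ ell.}}\SO_a(\varphi)=\Tr\mathbf 1(\varphi)+R(\varphi)+\sum_i\sum_{\xi\neq0}\widehat\Psi_i(\xi)-\sum_{a\textup{ non-ell.}}\sum_i\Psi_i(a).
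\]
For $0<\varepsilon<1/4$, with a constant $C$ independent of $\varphi_S$,
\[
|R(\varphi)|\le C\int_{G(F_S)}|\varphi_S(\gamma)|\min\bigl(1,|\Delta(\gamma)|_S^{-\varepsilon}\bigr)\,d\gamma .
\]
\end{thc}

We do not estimate the nonzero frequencies or the non-elliptic terms. Our local factors are attached to the unit element of the Hecke algebra, so a place carrying any other Hecke operator must be put in $S$.

\subsection{Organization of the paper and remarks on the proofs}

In Sec. \ref{s:arcs}, we construct $K_n$. Symmetric powers of local systems are familiar from \cite{Lau}. For $\mathrm{SL}_2$, the complex $K_n$ extends the quadratic character of the resultant. Middle extensions of this sort were used for multiple Dirichlet series by Diaconu and Pa\c sol \cite{DP} and by Sawin \cite{Saw}.

In Sec. \ref{s:mac}, we prove Th. B. The main point is that $\cK_n$ is still a middle extension when $n$ is large and evaluation is no longer smooth. We deduce this from the logarithmic vector fields of the discriminant \cite{Sai}.

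In Sec. \ref{s:fe}, we prove the functional equation and the special value. We split off the abelian part of a Hitchin fiber, in the spirit of Ng\^o's freeness theorem for the cap product, and we globalize as in \cite[Sec. 8.6]{Ngo}.

In Sec. \ref{s:mean}, we compute the mean value. Its limit as $q\to\infty$ is a Molien series, and its value at $t=q^{-1}$ is a volume. These two facts and purity determine it.

In Sec. \ref{s:poisson}, we pass to groups and to $p$-adic fields, and prove Th. C by Altu\u g's method of the approximate functional equation.

In App. \ref{s:app}, we derive the transfer lemma from a theorem of Bradley-Williams and Halupczok.

\section{Zeta functions of arcs}\label{s:arcs}

In this section, we define the local zeta functions and establish the properties that need no global argument.

\subsection{The complexes $K_n$}
For a local system $\cL$ on a dense open subset of a smooth variety $M$, we write $\IC(\cL)$ for its middle extension, shifted to lie generically in degree $0$. We call such complexes {\em IC complexes}. A complex $K$ which is generically in degree $0$ is an IC complex if and only if, at each point of codimension $c>0$, the stalks of $K$ and of $\mathbb DK[-2\dim M]$ vanish in degrees $\ge c$. The property is local in the smooth topology. It is preserved by external products and by direct images under finite surjections of smooth varieties.

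\begin{cons}\label{cons:K}
Let $X$ be a smooth curve over $k$, and $Y\to X$ a smooth quasi-projective morphism. Let $V$ be a local system with finite monodromy on a dense open subset $Y^\circ\subset Y$. Let $Y^{[n]}$ be the scheme of pairs $(E,y)$, where $E\in X_n$ and $y$ is a section of $Y$ over $E$. It is smooth over $X_n$.

On the dense open subset where $E=x_1+\dots+x_n$ is reduced and $y(E)\subset Y^\circ$, we have the local system $V^{(n)}$ with stalks $\bigotimes_iV_{y(x_i)}$. Put $K_n=\IC(V^{(n)})$. For $x\in X(k)$ and a section $y$ over $\widehat\cO_x$, put
\[
Z_{y,x}(t)=\sum_{n\geq0}\Tr\bigl(\Fr,(K_n)_{(nx,\,y|_{nx})}\bigr)\,t^n.
\]
For any closed point $x$, we define $Z_{y,x}$ after extending scalars to $k(x)$. When $Y=\bA^1\times Y_0$ over $\bA^1$, we write $Y_0^{[n]}$ and $Z_y=Z_{y,0}$.
\end{cons}

\begin{lemma}\label{l:formal}
\begin{enumerate}
\item[]
\item The formation of $K_n$ commutes with pull-back along smooth morphisms $Y'\to Y$ over $X$. It commutes with \'etale base change $X'\to X$, over the locus of divisors that map isomorphically to their images.
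\item Over pairs of disjoint divisors, $K_{m+n}$ pulls back to $K_m\boxtimes K_n$.
\item Along a section $y:U\to Y^\circ$ over an open subset $U\subset X$, the complex $K_n$ pulls back to the $n$-th external symmetric power of $y^*V$ on $U_n$.
\item If $V=V'\oplus V_0$ with $V_0$ pulled back from $\operatorname{Spec}k$, then $Z_{y,x}$ for $V$ is the product of $Z_{y,x}$ for $V'$ and $\det(1-t\Fr_x|V_0)^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2) the maps between the schemes $Y^{[n]}$ are smooth by the infinitesimal criterion, and the local systems agree generically.

For (3), the scheme $(Y^\circ)^{[n]}\times_{X_n}X^n$ is smooth, and finite over $(Y^\circ)^{[n]}$. Hence $K_n$ is the $S_n$-invariant part of the direct image of the local system $\bigotimes_iV_{y(x_i)}$.

For (4), let $i+j=n$. The smooth scheme $Y^{[n]}\times_{X_n}(X_i\times X_j)$ is finite over $Y^{[n]}$ and smooth over $Y^{[i]}\times X_j$. Pull back $K_i(V')\boxtimes\Sym^jV_0$, push it forward to $Y^{[n]}$, and sum over $i,j$. The result is an IC complex which is generically $V^{(n)}$. Now take stalks at $nx$.
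\end{proof}

By (1), the series $Z_y$ does not depend on the uniformizer. By (2), a global section $y$ gives an Euler product
\begin{equation}\label{eq:euler}
\sum_nt^n\sum_{E\in X_n(k)}\Tr\bigl(\Fr,(K_n)_{(E,y|_E)}\bigr)=\prod_{x\in|X|}Z_{y,x}(t^{\deg x}).
\end{equation}

\subsection{The spaces of characteristic polynomials}
We treat two cases together. In the {\em Lie algebra case}, $\frY=\frg$ and $\frC=\frc$. In the {\em group case}, $G$ is split, semisimple and simply-connected, $\frY=G$, and $\frC=T/W\cong\bA^r$ has discriminant $\Delta=\prod_{\alpha\in\Phi}(1-\alpha)$. In both cases we have $\chi:\frY\to\frC$ and the local system $V$ on $\frC^{\rs}$. So we have $Z_a$ for $a\in\frC(\cO)$, and $d,c,\delta,L_a$ for regular $a$.

Give $\frY(\cO)$ the Haar measure of total mass $\#\frY(k)/\#G(k)$. Let $\theta(a)$ be the density of its push-forward with respect to $da$. It is locally constant on regular elements. If it is constant on $a+\varpi^n\frC(\cO)$, with $n\geq1$, then
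\begin{equation}\label{eq:theta}
\theta(a)=q^{rn}\,\frac{\#\{y\in\frY(\cO/\varpi^n):\chi(y)\equiv a\}}{\#G(\cO/\varpi^n)}.
\end{equation}

\begin{lemma}\label{l:vol}
In the Lie algebra case, $\theta(a)=q^{-\delta(a)}L_a(q^{-1})\SO_a$. This also holds over a $p$-adic field with residue field $k$.
\end{lemma}
\begin{proof}
Let $J_a$ be the regular centralizer over $\cO$, and $J^\flat$ the N\'eron model of $T_a$. The regular part of $\chi^{-1}(a)$ is the smooth $\cO$-scheme $G/J_a$. So the Gelfand--Leray form on it is the quotient of generators of the invariant top forms of $G$ and of $J_a$. The first generator gives $G(\cO)$ the volume $\#G(k)/q^{\dim G}$. The second gives the parahoric subgroup of $T_a(F)$ the volume $[\Lie J^\flat:\Lie J_a]\,L_a(q^{-1})^{-1}$.

To compute the index, use a unimodular invariant form on $\frg$. The lattice $\Lie J_a$ is spanned by the gradients of the basic invariants, so its Gram determinant has valuation $d(a)$. As $T_a$ is tame, $\Lie J^\flat$ consists of the integral elements of $\Lie T_a$, and its Gram determinant has valuation $c(a)$. The index is therefore $q^{\delta(a)}$.
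\end{proof}

In the Lie algebra case, $\frg$ is the sum of its center and its derived algebra, and $V=V_0\oplus V'$ accordingly. Passing from the derived algebra to $\frg$ multiplies $Z_a$ and $L_a$ by $\det(1-t\Fr|V_0)^{-1}$, by Lem. \ref{l:formal}(1) and (4). It multiplies $\theta$ by the value of this factor at $t=q^{-1}$. We use this to reduce statements to semisimple groups.

\begin{lemma}\label{l:descent}
Let $\bar a\in\frC(k)$. There is a connected reductive group $H$ of rank $r$ over $k$ such that $[\frY/G]\to\frC$ near $\bar a$ and $[\frh/H]\to\frc_H$ near $0$ become isomorphic over a common \'etale neighborhood with residue field $k$. Hence there is an isometry between the residue class of $\bar a$ in $\frC(\cO)$ and that of $0$ in $\frc_H(\cO)$ which preserves $d(a)$, $V_a$, $Z_a$ and $\theta(a)$.
\end{lemma}
\begin{proof}
Let $s\in\frY(k)$ be a semisimple lift of $\bar a$, and $H$ its centralizer. This group is connected, and its Coxeter numbers are at most $h$. Let $\frY_H$ be $\frh$ or $H$, according to the case.

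The map $G\times^H\frY_H\to\frY$ is \'etale at $s$. There is also an $H$-equivariant map $\frY_H\to\frh$ which is \'etale at $s$ and sends $s$ to $0$. In the Lie algebra case it is translation. In the group case it sends $y$ to the projection of $\mathrm{Ad}(s^{-1}y)-1\in\mathrm{End}(\frg)$ to $\mathrm{ad}(\frh)$ under the trace form, which is nondegenerate on $\mathrm{ad}(\frh)$ since $p>2h$. Luna's fundamental lemma \cite[Sec. 6]{BR}, applied to these two maps, gives the first assertion.

The quotient stack determines the regular semisimple locus, its reduced complement $\Delta=0$, and the centralizers. It also determines the quotient in \eqref{eq:theta}, by Lang's theorem. The assertion on $Z_a$ follows from Lem. \ref{l:formal}(1).
\end{proof}

\begin{lemma}\label{l:simple}
In the Lie algebra case, if $d(a)\le1$, then $Z_a=L_a$ and $\SO_a=1$.
\end{lemma}
\begin{proof}
The group $H$ of Lem. \ref{l:descent} has semisimple rank at most one, since its discriminant is smooth or nonzero at $0$. Tori are immediate. It remains to treat $\mathfrak{sl}_2$ with $\val a=1$, where $L_a=1$.

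Here $V$ is a Kummer sheaf of order two on $\frc=\bA^1$, and $V^{(n)}$ is its pull-back under the norm map $(E,a)\mapsto\mathrm{Nm}_E(a)$. Take $a$ as the coordinate $\varpi$ on the curve. Along the section $a$, the norm is the constant term of the monic equation of $E$, up to sign. So the norm map is smooth at $(n\cdot0,a)$, with value $0$, and $z_n(a)=0$ for $n\ge1$.

An element of $\frg(\cO)$ above $a$ reduces to one of the $q^2-1$ nonzero nilpotent elements, at which $\chi$ is smooth. Hence $\theta(a)=1$, and Lem. \ref{l:vol} gives $\SO_a=1$.
\end{proof}

\subsection{Moving along logarithmic vector fields}\label{ss:flow}
Let $G$ be semisimple, and let $f_1,\dots,f_r$ be basic invariants of $\frg$ over $k$. Taking gradients for the Killing form, define
\[
\widetilde\phi:\frg\times\bA^r\to\frg,\qquad \widetilde\phi(y,b)=y+\sum_ib_i\nabla f_i(y).
\]
This map is $G$-equivariant and preserves $\frt$. It induces $\phi:\frc\times\bA^r\to\frc$ with $\phi(a,0)=a$. The derivative of $\phi$ in $b$ at $b=0$ is the matrix $\Sigma=((\nabla f_i,\nabla f_j))$. Its determinant is a nonzero constant times $\Delta$, and its columns are tangent to the divisor $\Delta=0$.

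Both $\phi$ and the projection $\pr$ are smooth near $b=0$. Since $\widetilde\phi$ is $W$-equivariant on $\frt$, we have $\phi^*V\cong\pr^*V$ generically. Lem. \ref{l:formal}(1) gives
\begin{equation}\label{eq:flow}
\phi^{[n]*}K_n\cong\pr^{[n]*}K_n\quad\text{near the locus $b=0$ in }(\frc\times\bA^r)^{[n]}.
\end{equation}

\begin{lemma}\label{l:const}
Let $a\in\frc(\cO)$ be regular and $a'\equiv a\bmod\varpi^{2d(a)+1}$. Then $a$ and $a'$ have the same $d$, $V_a$, $Z_a$ and $\theta$.
\end{lemma}
\begin{proof}
By Newton's lemma, $a'=\phi(a,b)$ for some $b\in\varpi\cO^r$. Thus $V_{a'}\cong V_a$, and $Z_{a'}=Z_a$ by \eqref{eq:flow}. The maps $\widetilde\phi(\cdot,b)$ and $\phi(\cdot,b)$ are congruent to the identity modulo $\varpi$. They are therefore measure-preserving bijections of $\frg(\cO)$ and $\frc(\cO)$, compatible with $\chi$. Hence $\theta(a')=\theta(a)$.
\end{proof}

\section{The Macdonald formula}\label{s:mac}

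In this section, we prove Th. B. We assume that $G$ is semisimple and nontrivial.

\subsection{The Hitchin base}
Let $X$ be smooth, projective and geometrically connected of genus $g_X$. Let $\frc_D=\bigoplus_i\cO_X(d_iD)$ and $\cA=\upH^0(X,\frc_D)$. As $V$ is $\mathbb G_m$-equivariant, it defines a local system on $\frc_D^{\rs}$.

For a geometric point $a$ of $\cA$ with $\Delta(a)\ne0$, let $d_x$ be the order of $\Delta(a)$ at $x$. Let $j:U_a\hookrightarrow X$ be the complement of the zeros of $\Delta(a)$, which is affine. The open subset $\cA_N$ is defined by
\[
\sum_x\max(d_x-1,0)\le N.
\]
We assume $\deg D>N+g_X$. On $\cA_N$ we have $\delta_a:=\sum_x\delta_x\le N$.

\begin{lemma}\label{l:ani}
For $a\in\cA_N$, we have $\upH^0(U_a,V_a)=0=\upH^2_c(U_a,V_a)$.
\end{lemma}
\begin{proof}
If the monodromy fixes a nonzero vector, it lies in the Weyl group $W_M$ of a proper standard Levi subgroup, up to conjugacy. Then $a$ lifts to a section of $(\frt/W_M)_D$. The product of the positive roots outside $M$ is $W_M$-invariant, and its square divides $\Delta$. Its value on the lift has at least $\deg D>N$ zeros with multiplicity, contradicting $a\in\cA_N$. The second equality follows by duality.
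\end{proof}

Over the dense open subset $\cA_0$, the groups $\upH^1(X,j_*V_a)$ form a local system $\cH$. It has a symplectic pairing with values in $\Ql(-1)$, and rank
\[
2g=r(2g_X-2)+|\Phi|\deg D.
\]
For general $a\in\cA_N$, the Euler characteristic formula gives $\dim\upH^1(X,j_*V_a)=2g-2\delta_a$.

Let $\ev:X_n\times\cA_N\to\frc_D^{[n]}$ be the evaluation map, and $\cK_n=\ev^*K_n$.

\begin{prop}\label{p:IC}
For every $n$, the complex $\cK_n$ is an IC complex.
\end{prop}
\begin{proof}
We work over $\bar k$, near a point $(E,a)$ with $E=\sum n_xx$. At each $x\in E$, choose an \'etale coordinate $\varpi_x$ and a trivialization of $\cO_X(D)$. By Lem. \ref{l:formal}, an \'etale neighborhood $\mathcal U\subset\prod_xX_{n_x}\times\cA_N$ of $(E,a)$ has a map
\[
e:\mathcal U\to Y:=\prod_x\frc^{[n_x]}
\]
with $\cK_n|_{\mathcal U}=e^*K$, where $K=\boxtimes_xK_{n_x}$.

Let $B_x$ be the product of $\mathbb G_a$ and the space of $r$-tuples of polynomials of degree $<n_x$, and let $B=\prod_xB_x$. Define $\psi:Y\times B\to Y$ on each factor by applying $\phi^{[n_x]}$ and then translating $\bA^1$. By \eqref{eq:flow} and the translation invariance of $K_{n_x}$, we have $\psi^*K\cong\pr^*K$ near $Y\times\{0\}$. It therefore suffices to show that
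\[
\psi\circ(e\times\mathrm{id}):\mathcal U\times B\to Y
\]
is smooth at $(E,a,0)$. For then $\pr^*\cK_n$ is an IC complex near this point, and so is $\cK_n$ near $(E,a)$.

The differential surjects onto the directions that move the divisors. The remaining directions form a quotient of $\bigoplus_{x\in E}\widehat\cO_x^{\,r}$. The image of the differential contains the following vectors among them:
\begin{enumerate}
\item[(i)] the expansions of global sections of $\frc_D$;
\item[(ii)] for each $x$ separately, the submodule $\Sigma(a)\widehat\cO_x^{\,r}$;
\item[(iii)] for each $x$ separately, the vector $da/d\varpi_x$, obtained by translating and then moving the divisor back.
\end{enumerate}
The submodule (ii) has colength $d_x$, and contains $\varpi_x^{d_x}\widehat\cO_x^{\,r}$. If $d_x=1$, it is the space of vectors tangent to the discriminant at $a(x)$, and the vector (iii) is not in it. So (ii) and (iii) give everything at the points with $d_x\le1$. The divisor $\sum_{d_x\ge2}d_xx$ has degree at most $2N$. Since $d_i\deg D-2N>2g_X-2$, global sections of $\frc_D$ surject onto sections over this divisor. This proves smoothness.
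\end{proof}

\subsection{The direct image}

\begin{theorem}\label{th:mac}
On $\cA_N$ we have $\bR\pi_{n*}\cK_n\cong\IC(\wedge^n\cH)[-n]$.
\end{theorem}
\begin{proof}
Over $\cA_0$, the sheaf $j_*V$ on $X\times\cA_0$ is \'etale locally pulled back from a curve. Its relative external symmetric power is thus an IC complex, and equals $\cK_n$ by Prop. \ref{p:IC}. By the K\"unneth formula and Lem. \ref{l:ani},
\[
\bR\pi_{n*}\cK_n|_{\cA_0}\cong\Sym^n(\cH[-1])=\wedge^n\cH[-n].
\]
Since $V$ is self-dual and $\pi_n$ is proper, Prop. \ref{p:IC} shows that $\bR\pi_{n*}\cK_n[n+\dim\cA]$ is Verdier self-dual up to a Tate twist. It remains to show that its stalks satisfy the strict support condition. That is, for a geometric point $a$ over a point of codimension $c>0$, the group $\upH^*(X_n,\cK_n|_a)$ must vanish in degrees $\ge n+c$.

Stratify $X_n$ by the subsets $E_0+(U_a)_{m}$. Here $E_0$ runs over the finitely many effective divisors of degree $n_0\le n$ supported on $X-U_a$, and $m=n-n_0$. By Lem. \ref{l:formal}(2) and (3) and Lem. \ref{l:ani}, the compactly supported cohomology of such a stratum is
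\[
(\cK_{n_0})_{(E_0,a)}\otimes\wedge^m\upH^1_c(U_a,V_a)[-m].
\]
The divisor $E_0$ is algebraic over the residue field of the point under $a$. So $(E_0,a)$ lies over a point of codimension $n_0+c$ in $X_{n_0}\times\cA_N$. By Prop. \ref{p:IC}, the first factor lies in degrees $<n_0+c$. The product lies in degrees $<n+c$, as required.
\end{proof}

\subsection{Comparison with the Hitchin complex}
We now recall what we need from \cite{Ngo}. By Lem. \ref{l:ani}, the set $\cA_N$ lies in the anisotropic locus. Suppose that $D$ is twice a divisor and that $\deg D$ is large in terms of $N$. Then the strata with $\delta_a\leq N$ have codimension at least $\delta_a$ \cite[Prop. 5.7.2]{Ngo}. The stable part below is the part on which the component groups of the Picard stack act trivially.

\begin{theorem}[Ng\^o]\label{th:ngo}
Under these assumptions, $\cM$ is a smooth Deligne--Mumford stack, and $f:\cM\to\cA_N$ is proper with fibers of dimension $g$. Moreover:
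\begin{enumerate}
\item The perverse cohomology sheaf of $(\bR f_*\Ql)_{\st}$ in degree $n+\dim\cA$ is $\IC(\wedge^n\cH)[\dim\cA]$.
\item For $a\in\cA_N(k)$, with $\Lambda_a(t)=\det(1-t\Fr\,|\,\upH^1(X,j_*V_a))$,
\[
\Tr\bigl(\Fr,\upH^*(\cM_a)_{\st}\bigr)=\Lambda_a(1)\prod_{x\in|X|}\SO_{a,x}.
\]
\end{enumerate}
\end{theorem}

Part (1) is the support theorem \cite[Sec. 7.8]{Ngo}, together with the description of the fibers over $\cA_0$ by Prym varieties \cite[Sec. 4.7 and 4.8]{Ngo}. Part (2) is the point count of \cite[Sec. 8.2 and 8.4]{Ngo}. There, the first factor is the number of points of the neutral component of the stack of $J_a^0$-torsors, and the measures give $J_a^0(\widehat\cO_x)$ volume $1$. Replacing $J_a^0$ by its connected N\'eron model multiplies each orbital integral by the local index, and divides the first factor by the product of these indices. The first factor then counts the points of an abelian variety whose $\upH^1$ is $\upH^1(X,j_*V_a)$. This gives the form stated.

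\begin{cor}\label{c:euler}
Th. B holds. For $a\in\cA_N(k)$,
\begin{equation}\label{eq:global}
\prod_xZ_{a,x}(t^{\deg x})=\sum_n(-t)^n\Tr\bigl(\Fr,\IC(\wedge^n\cH)_a\bigr).
\end{equation}
\end{cor}
\begin{proof}
Combine Th. \ref{th:mac} with Th. \ref{th:ngo}(1), the Lefschetz trace formula and \eqref{eq:euler}. By the decomposition theorem \cite{BBD}, the stalks of the perverse cohomology sheaves are the graded pieces of the perverse filtration.
\end{proof}

\section{The functional equation and the special value}\label{s:fe}

In this section, we extract the local statements from \eqref{eq:global}.

\subsection{Splitting off the abelian part}
Keep the assumptions of Th. \ref{th:ngo}, and let $a\in\cA_N(k)$. Let $\cA^h$ be the henselization of $\cA$ at $a$, and $\cA_0^h$ the preimage of $\cA_0$ in it. Write $H_a=\upH^1(X,j_*V_a)$, and view it as a local system on $\cA^h$ pulled back from $\operatorname{Spec}k$.

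\begin{lemma}\label{l:split}
On $\cA_0^h$ there is an orthogonal decomposition $\cH\cong H_a\oplus\cH'$, where $\cH'$ is symplectic of rank $2\delta_a$. We have
\begin{equation}\label{eq:localmac}
\prod_xP_{a,x}(t^{\deg x})=\sum_{j=0}^{2\delta_a}(-t)^j\Tr\bigl(\Fr,\IC(\wedge^j\cH')_a\bigr).
\end{equation}
The eigenvalues of $\Fr$ on $\IC(\wedge^j\cH')_a$ are algebraic integers of absolute value at most $q^{\delta_a}$.
\end{lemma}
\begin{proof}
Let $u:U\to\cA_N$ be the smooth family of the curves $U_a$, and put $\mathcal F=\bR^1u_!V$. Cup product gives a pairing $\mathcal F\otimes\mathcal F\to\Ql(-1)$. The natural map $\mathcal F|_{\cA_0}\to\cH$ respects the pairings.

The stalk $\mathcal F_a=\upH^1_c(U_a,V_a)$ is an extension of $H_a$, which has weight $1$, by a space of weight $0$. So $H_a$ lifts to a Frobenius-stable subspace of $\mathcal F_a$, on which the pairing is perfect. Since $\cA^h$ is henselian, this inclusion extends to a morphism $H_a\to\mathcal F|_{\cA^h}$ compatible with the pairings. The resulting map $H_a\to\cH$ on $\cA_0^h$ is an isometric embedding. Let $\cH'$ be its orthogonal complement.

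Middle extension is computed by direct images and truncations. It thus commutes with passage to $\cA^h$, with direct sums, and with tensoring by $\wedge^iH_a$. Hence
\begin{equation}\label{eq:split}
\IC(\wedge^n\cH)_a=\bigoplus_{i+j=n}\wedge^iH_a\otimes\IC(\wedge^j\cH')_a .
\end{equation}
By Lem. \ref{l:ani} and the trace formula, $\prod_xL_{a,x}(t^{\deg x})=\Lambda_a(t)$. Dividing \eqref{eq:global} by this identity gives \eqref{eq:localmac}.

Let $\lambda$ be an eigenvalue on $\IC(\wedge^j\cH')_a$. Take $i=0$ and $i=2g-2\delta_a$ in \eqref{eq:split}. By Th. \ref{th:ngo}(1), both $\lambda$ and $q^{g-\delta_a}\lambda$ occur in $\upH^*(\cM_a)$. As $\cM_a$ is proper of dimension $g$, the eigenvalues there are algebraic integers of absolute value at most $q^g$.
\end{proof}

\subsection{The local theorem}
We return to a reductive group $G$, in the Lie algebra case. Let $k_m$ be the extension of $k$ of degree $m$, and $\cO_m=k_m[[\varpi]]$.

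\begin{theorem}\label{th:fe}
Parts \textup{(1)}, \textup{(2)} and \textup{(3)} of Th. A hold. In particular $Z_a(q^{-1})=\theta(a)$ for regular $a$. Moreover, there are constants $C_j$ such that, for all $m$ and all regular $a\in\frc(\cO_m)$, the coefficient $p_j(a)$ of $t^j$ in $P_a$ satisfies
\begin{equation}\label{eq:bound}
|p_j(a)|\le C_j\,q^{m\delta(a)}.
\end{equation}
\end{theorem}
\begin{proof}
We may assume $G$ semisimple and nontrivial. Fix a regular $a_0\in\frc(\cO)$, and put $N=d(a_0)$ and $\delta=\delta(a_0)$. Take $X=\mathbb P^1$ and $D$ a large even multiple of $\infty$.

Let $B\subset\cA$ be the affine space of sections congruent to $a_0$ modulo $\varpi^{2N+1}$ at $0$. For $x\neq0$, the space $B$ surjects onto first-order jets at $x$. Since $\Delta$ is reduced, the condition $d_x\ge2$ has codimension $2$. So a dense open subset of $B$ consists of sections with $d_x\le1$ for all $x\ne0$. These lie in $\cA_N$. For all large $m$, there is such a section $a$ over $k_m$.

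Work over $k_m$ for the moment. By Lem. \ref{l:simple} and Lem. \ref{l:const}, the left side of \eqref{eq:localmac} is $P_{a_0}(t)$. It is therefore a polynomial with constant term $1$ and degree at most $2\delta$. The symplectic pairing gives
\[
\wedge^{2\delta-j}\cH'\cong\wedge^j\cH'(j-\delta),
\]
so $p_{2\delta-j}=q^{m(\delta-j)}p_j$. This is the functional equation. Now put $t=1$ in \eqref{eq:global} and use Th. \ref{th:ngo}. We obtain $\Lambda_a(1)P_{a_0}(1)=\Lambda_a(1)\SO_{a_0}$, and $\Lambda_a(1)\neq0$. This proves (2) and (3) over $k_m$, for all large $m$.

We descend to $k$. The coefficient $p_j(a_0)$ over $k_m$ is a finite sum $\sum_\lambda n_\lambda\lambda^m$, with distinct $\lambda\ne0$ and nonzero integers $n_\lambda$. Indeed it is a trace on a virtual representation built from the stalks of $K_0,\dots,K_j$ and the exterior powers of $V_{a_0}^I$. The sum $\sum|n_\lambda|$ is bounded by a constant $C_j$, independent of $a_0$ and of its field of definition. By Lem. \ref{l:vol}, Lem. \ref{l:const} and \eqref{eq:theta} with $n=2N+1$, the identity (3) becomes an equality of sums of the same kind after clearing denominators. Such an equality holds for all $m\geq1$ once it holds for all large $m$. This proves (2) and (3) over $k$.

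Choose $m$ large with the numbers $\lambda^m$ distinct, and a section $a$ over $k_m$ as above. Apply \eqref{eq:localmac} over all finite extensions of $k_m$. Each $\lambda^m$ must then be an eigenvalue on $\IC(\wedge^j\cH')_a$. By Lem. \ref{l:split}, $\lambda$ is an algebraic integer and $|\lambda|\le q^\delta$. The same argument applies over any finite extension of $k$, which proves \eqref{eq:bound}.

Finally, $V^{(n)}$ has rational traces. By Gabber's theorem \cite{Fu}, so does $K_n$, and they are independent of $\ell$. Hence $z_n(a)\in\ZZ$ for regular $a$. By construction $z_n(a)$ depends only on $a\bmod\varpi^n$, so it is an integer for every $a$.
\end{proof}

\section{The mean value}\label{s:mean}

In this section, we prove the last two parts of Th. A. We write $Q=q^m$. All estimates are for $m\to\infty$. We shall use the following elementary fact: if $\sum n_\lambda\lambda^m=O(R^m)$, with distinct $\lambda$ and nonzero $n_\lambda$, then every $|\lambda|\le R$.

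\subsection{Two lemmas}

\begin{lemma}\label{l:small}
The integral of $Q^{\delta(a)}$ over $\{a\in\frc(\cO_m):d(a)>0\}$ is $O(Q^{-1/2})$.
\end{lemma}
\begin{proof}
A regular $a$ defines a $W$-torsor $\xi$ over $k_m((\varpi))$. The tame Galois group has two topological generators, so there are at most $|W|^2$ such torsors. The element $a$ lies in the image of the lattice $\frt_\xi(\cO_m)$ of integral elements in the twisted Cartan algebra. After extension of scalars this lattice is contained in the standard one. So the Jacobian of $\frt_\xi(\cO_m)\to\frc(\cO_m)$ has absolute value at most $Q^{-d/2}=Q^{-\delta-c/2}$.

A ramified $\xi$ has $c\ge1$, and contributes at most $Q^{-1/2}$. For unramified $\xi$, the subset of $\frt_\xi(\cO_m)$ where $d>0$ has volume at most $|\Phi|/Q$.
\end{proof}

Let $\rho:\frc^{[n]}\to\bA^1_n$ be the projection, a vector bundle of rank $rn$ over the $n$-th symmetric power of the line. Let $M_n$ be the stalk of $\rho_!K_n[2rn](rn)$ at $n\cdot0$. By the trace formula,
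\[
\mu_n(m):=\int_{\frc(\cO_m)}z_n(a)\,da=\Tr(\Fr^m,M_n).
\]

\begin{lemma}\label{l:pure}
The group $\upH^i(M_n)$ is pure of weight $i$.
\end{lemma}
\begin{proof}
The complex $K_n$ is pure of weight $0$ \cite{BBD}. It is equivariant for the dilations of $\frc$, which contract $\frc^{[n]}$ to the zero section $\iota$. Hence $\rho_!K_n\cong\iota^!K_n$. The left side has weights $\le0$ and the right side has weights $\ge0$, so both are pure. The complex $\rho_!K_n$ is also equivariant for the dilations of $\bA^1$, which contract $\bA^1_n$ to $n\cdot0$. Its stalk at this point equals its global cohomology, and is pure for the same reason.
\end{proof}

\subsection{The computation}
Put $\eta_n(m)=\Tr(\Fr^m,(\Sym^nV_T)^W)$, so that
\[
\sum_n\eta_n(m)t^n=\prod_i(1-\epsilon_i^mt^{d_i})^{-1}.
\]

\begin{theorem}\label{th:mean}
We have $\mu_n(m)=\eta_n(m)$ for all $n$ and $m$.
\end{theorem}
\begin{proof}
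We first compare leading terms. On the set $d(a)=0$, the coefficient $z_n(a)$ is the trace of Frobenius on $\Sym^nV_a$. Counting the points of the twisted forms of $\frt^{\rs}$, we see that this set contributes
\[
\frac1{|W|}\sum_{w\in W}\Tr(w\Fr^m,\Sym^nV_T)+O(Q^{-1})=\eta_n(m)+O(Q^{-1})
\]
to $\mu_n(m)$. By \eqref{eq:bound} and Lem. \ref{l:small}, the rest contributes $O(Q^{-1/2})$. By Lem. \ref{l:pure}, different groups $\upH^i(M_n)$ cannot cancel. So $\upH^i(M_n)=0$ for $i>0$, and the trace of $\Fr^m$ on $\upH^0(M_n)$ is $\eta_n(m)$.

We next use the value at $t=Q^{-1}$. By Th. \ref{th:fe} and Steinberg's formula for $\#G(k_m)$,
\begin{equation}\label{eq:mass}
\int_{\frc(\cO_m)}Z_a(Q^{-1})\,da=\frac{Q^{\dim G}}{\#G(k_m)}=\sum_n\eta_n(m)Q^{-n}.
\end{equation}
We claim that, for each fixed $N$, the left side equals
\begin{equation}\label{eq:trunc}
\sum_{n\le N}\mu_n(m)Q^{-n}+O(Q^{-N-1}).
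\end{equation}

Split the integral according to whether $d(a)\le l$ or $d(a)>l$, for an integer $l$ to be chosen. On the first set $P_a$ has degree at most $l$. So \eqref{eq:bound} gives $|z_n(a)|\le C(n+1)^rQ^{\delta(a)}$, with $C$ depending only on $l$. By Lem. \ref{l:small}, the terms with $n>N$ contribute $O(Q^{-N-1})$ on this set.

For the second set, note that a nonzero polynomial of degree $e$ has valuation $>l$ only on a set of volume $O(Q^{-l/e})$. Indeed, after a linear change of coordinates over $\bar k$ it is monic in one variable, so the corresponding jet scheme has codimension at least $l/e$. Apply this to $\Delta$ on $\frg$ and on $\frc$. The first application bounds the integral of $Z_a(Q^{-1})=\theta(a)$ over the second set. The second bounds the integrals of $z_0,\dots,z_N$, since these functions are bounded by a fixed power of $Q$. For large $l$ all these integrals are $O(Q^{-N-1})$. This proves the claim.

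Comparing \eqref{eq:mass} and \eqref{eq:trunc} gives
\[
\sum_{n\le N}\sum_{i<0}(-1)^i\Tr\bigl(\Fr^m,\upH^i(M_n)(n)\bigr)=O(Q^{-N-1}).
\]
The term indexed by $(n,i)$ has weight $i-2n$, and its sign is determined by the parity of this weight. So nothing cancels, and every nonzero term has $i-2n\le-2N-2$. Letting $N\to\infty$, we find $\upH^i(M_n)=0$ for $i<0$.
\end{proof}

\begin{cor}\label{c:class}
In the Lie algebra case and in the group case, the mean of $z_n$ over the residue class of $\bar a\in\frC(k)$ is the trace of $\Fr$ on the stalk at $\bar a$ of $j_*\Sym^nV$, where $j:\frC^{\rs}\hookrightarrow\frC$.
\end{cor}
\begin{proof}
By Lem. \ref{l:descent}, it suffices to treat Lie algebras, which we do by induction on $\dim G$. The same lemma gives the result at non-central $\bar a$. At central $\bar a$, translation shows that the difference of the two sides is the same as at $0$.

It therefore suffices to compare the sums over all $\bar a$. The means add up to $q^r\eta_n(1)$, by Th. \ref{th:mean}. The traces add up to the trace on $(\upH^*_c(\frt)\otimes\Sym^nV_T)^W$, which is also $q^r\eta_n(1)$.
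\end{proof}

\begin{cor}\label{c:zero}
If $G$ is split, then $Z_0(t)=\prod_i(1-q^{d_i-1}t^{d_i})^{-1}$.
\end{cor}
\begin{proof}
By Lem. \ref{l:formal}(2) and Th. \ref{th:mean}, the trace of $\rho_!K_n(rn)$ at a divisor $E$ is the number of ways to write $E=\sum_id_iE_i$ with $E_i$ effective. This holds over every $k_m$. So in the Grothendieck group,
\[
[\rho_!K_n(rn)]=\sum_{\sum d_in_i=n}[\sigma_*\Ql],\qquad \sigma:\prod_i\bA^1_{n_i}\to\bA^1_n,\quad (E_i)\mapsto\sum d_iE_i .
\]
The maps $\sigma$ are finite. Verdier duality gives $[\rho_*K_n]=\sum[\sigma_*\Ql(\sum_in_i-n)]$. By contraction, $\rho_*K_n$ is the restriction of $K_n$ to the zero section. Taking the stalk at $n\cdot0$ gives $z_n(0)=\sum\prod_iq^{(d_i-1)n_i}$.
\end{proof}

\section{Application to the trace formula}\label{s:poisson}

In this section, we prove Th. C. We first bring the local theory into the form needed there.

\subsection{Groups and $p$-adic fields}

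\begin{theorem}\label{th:group}
In the group case, parts \textup{(1)} and \textup{(2)} of Th. A hold, and $Z_a(q^{-1})=\theta(a)$ for regular $a$. The integral of $Z_a(t)$ over $\frC(\cO)$ is \eqref{eq:groupmean}.
\end{theorem}
\begin{proof}
The first assertions follow from Lem. \ref{l:descent} and Th. \ref{th:fe}. By Cor. \ref{c:class}, the integral of $z_n$ is $q^{-r}$ times the trace of $\Fr$ on $(\upH^*_c(T)\otimes\Sym^nV_T)^W$. The generating series is
\[
\frac1{|W|}\sum_{w\in W}\frac{\det(1-q^{-1}w\,|\,V_T)}{\det(1-tw\,|\,V_T)}.
\]
This equals \eqref{eq:groupmean} by Solomon's formula \cite{Sol}.
\end{proof}

\begin{theorem}\label{th:padic}
Fix a split group $G$ over $\ZZ$. There is a bound $p_0$ with the following property. For every non-archimedean local field $F$ of residue characteristic $>p_0$, there are series $Z_a(t)$, for $a\in\frC(\cO_F)$, satisfying Th. A\textup{(1)--(4)} in the Lie algebra case and Th. \ref{th:group} in the group case.
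\end{theorem}
\begin{proof}
We claim that there are finitely many polynomials over $\ZZ$ whose valuations and angular components at $a$ determine $d(a)$, $L_a$ and $\theta(a)$, by a rule depending only on the residue field, once $p$ is large. By quantifier elimination \cite{Pas}, it suffices to express these invariants in terms of definable data in the residue field and the value group.

This is clear for $d(a)$. By Artin induction, $L_a$ is determined by the residue degrees of the factors of the \'etale algebras cut out by $a$ in $\frt/W'$ or $T/W'$, for subgroups $W'\subset W$. These are first-order data. The function $\theta$ is the integral of a definable volume form over a definable family, so it is a constructible motivic function \cite{CHL}. Such a function is a finite sum of products of definable integers, powers of $q$ with definable exponents, cardinalities of definable subsets of powers of $k$, and factors $(1-q^i)^{-1}$. This proves the claim.

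By Lem. \ref{l:iso}, there is an isometric bijection $\iota:\frC(\cO_F)\to\frC(k[[\varpi]])$ preserving $d$, $L_a$ and $\theta$, and hence $\delta$. Put $Z_a=Z_{\iota(a)}$. An isometry preserves congruences and Haar measure, so all the assertions follow, using Lem. \ref{l:vol} for (3).
\end{proof}

\subsection{Global orbital $L$-functions}
From now on, $F$ is a global field and $G$ is nontrivial, split, semisimple and simply-connected, as in Th. C. A point $a\in\frC^{\rs}(F)$ is a stable conjugacy class. It is {\em elliptic} if $V_a$ has no Galois invariants.

In types $B$, $C$ and $D$, the representation $V_a$ is a sum of representations induced from characters. The same is true in type $G_2$, where $W$ is dihedral. For elliptic $a$ the inducing characters can be taken nontrivial, so the holomorphy hypothesis holds by Hecke's theorem.

Let $S$ be a nonempty finite set of places. For number fields, we require it to contain the archimedean places and those above the primes $\le p_0$, and we choose series as in Th. \ref{th:padic} at the other places. For a nonzero ideal $\frn$ of the ring $\cO_S$ of $S$-integers, with norm $|\frn|$, put
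\[
z_\frn(a)=\prod_{v\notin S}z_{v(\frn)}(a_v),\qquad a\in\frC(\widehat\cO^S).
\]
This function is periodic modulo $\frn$. We extend it by zero to $\frC(\mathbf A^S)$. Let $\bar z_\frn$ be its mean over $\frC(\widehat\cO^S)$. By \eqref{eq:groupmean},
\begin{equation}\label{eq:D}
\mathcal D(s):=\sum_\frn\bar z_\frn|\frn|^{-s}=\prod_{i=1}^r\frac{\zeta_F^S(d_is)}{\zeta_F^S((d_i-1)s+1)}.
\end{equation}
Since all $d_i\ge2$, this converges absolutely for $\operatorname{Re}s>1/2$. Note that $\mathcal D(1)=1$.

For $a\in\frC(\cO_S)$ with $\Delta(a)\ne0$, the {\em orbital $L$-function} is
\[
\cL(s,a)=\sum_\frn z_\frn(a)|\frn|^{-s}=L^S(s,V_a)\prod_{v\notin S}P_{a,v}(q_v^{-s}).
\]
For $a\in\frC^{\rs}(F_S)$, let $L_S(s,a)$ be the product of the Artin factors of $V_a$ at the places in $S$, and let $\mathfrak f_v(a)$ be the conductor exponent. Put
\[
\cQ(a)=d_F^{\,r}\,|\Delta(a)|_S\prod_{v\in S,\ v\nmid\infty}q_v^{\mathfrak f_v(a)}.
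\]
Here $d_F$ is the absolute discriminant, or $q^{2g_X-2}$ if $F$ is the function field of a curve $X$ with constant field $\mathbb F_q$. There are only finitely many possibilities for $L_S(s,a)$ and for $\cQ(a)/|\Delta(a)|_S$, and both are locally constant in $a$.

The representation $V_a$ is orthogonal, so its root number is $1$. For number fields this is \cite{FQ}; for function fields it follows from the symplectic pairing on $\upH^1$. Combining the Artin functional equation with Th. A(2) and the product formula, we get
\begin{equation}\label{eq:FE}
\Xi(s,a):=\cQ(a)^{s/2}L_S(s,a)\cL(s,a)=\Xi(1-s,a).
\end{equation}

\subsubsection{Measures}
Use Tamagawa measures on $G(\mathbf A)$, on $\frC(\mathbf A)$ and on centralizers. Factor the first two so that $G(\widehat\cO^S)$ and $\frC(\widehat\cO^S)$ have volume $1$. For elliptic $a$, let $\SO_a(\varphi)$ be the adelic stable orbital integral. Since $G$ has Tamagawa number $1$, the stable regular elliptic part of the trace formula is $\sum_a\SO_a(\varphi)$; see \cite{FLN}.

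Let $\theta_\varphi$ be the density of $\chi_*(\varphi_S\,d\gamma)$ on $\frC(F_S)$. Then $\int\theta_\varphi=\int\varphi=\Tr\mathbf 1(\varphi)$. The Tamagawa measure of the torus $T_a$ has local convergence factors $L_v(1,V_a)$ and global factor $L(1,V_a)^{-1}$. So for elliptic $a\in\frC(\cO_S)$,
\begin{equation}\label{eq:SOglobal}
\SO_a(\varphi)=\theta_\varphi(a)\,L^S(1,V_a)\prod_{v\notin S}\frac{\theta_v(a)}{L_v(1,V_a)}=\theta_\varphi(a)\,\cL(1,a).
\end{equation}
The last equality is the special value formula. Elliptic classes outside $\frC(\cO_S)$ contribute $0$.

\subsection{Poisson summation}

\begin{cons}\label{cons:Psi}
For number fields, put $\kappa(s)=\frac1{s}+\frac1{s-1}$, and let $\int_{(\sigma)}$ denote integration along $\operatorname{Re}s=\sigma$. For function fields, put $t=q^{-s}$ and $e=|W|$, and define
\[
\kappa(s)=\log q\cdot\frac{1-qt^2}{(1-t)(1-qt)}\cdot\frac{\beta(t)}{\beta(q^{-1})},\qquad
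\beta(t)=\left(\frac{(1-t^e)(1-(qt)^e)}{t^{e-1}(1-t)(1-qt)}\right)^{r}.
\]
In this case $\int_{(\sigma)}$ runs over one period. The function $\cQ(a)^{s/2}$ is periodic because $\cQ(a)$ is an even power of $q$. Indeed, $\det V_a$ is the character of the square root of $\pm\Delta(a)$, so $\mathfrak f_v(a)\equiv v(\Delta(a))\bmod2$.

In both cases $\kappa(1-s)=-\kappa(s)$. The only poles are at $s=0$ and $s=1$, up to periods, and the residues are $1$. Define
\[
w(y,a)=\frac1{2\pi\sqrt{-1}}\int_{(2)}y^{-s}\cQ(a)^{(s-1)/2}\frac{L_S(s,a)}{L_S(1,a)}\kappa(s)\,ds .
\]
Let $i=(\frn,\nu)$, where $\nu=(\nu_v)$ is a tuple of integers indexed by the finite places in $S$. Let $\mathbf 1_\nu$ be the indicator function of the conditions $v(\Delta(a))=\nu_v$. Put
\[
\Psi_i(a)=\mathbf 1_\nu(a_S)\,\theta_\varphi(a_S)\,w(|\frn|,a_S)\,z_\frn(a^S),
\]
extended by zero where $a_S\notin\frC^{\rs}(F_S)$.
\end{cons}

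\begin{lemma}\label{l:schwartz}
Each $\Psi_i$ is a Schwartz--Bruhat function of compact support. For function fields only finitely many are nonzero.
\end{lemma}
\begin{proof}
At finite places in $S$, the factor $\mathbf 1_\nu$ confines us to a compact subset of $\frC^{\rs}$, on which everything is locally constant. Moving the contour to the right gives
\begin{equation}\label{eq:decay}
w(y,a)\ll_Ay^{-A}\cQ(a)^{(A-1)/2}\qquad(A\ge2).
\end{equation}
The same bound holds for derivatives with respect to $\log\cQ$. For function fields, the integrand has no pole at $t=0$ once $y/\cQ(a)^{1/2}$ exceeds a constant, so $w$ vanishes there. This gives the last assertion.

At archimedean places, \eqref{eq:decay} shows that $w$ vanishes to infinite order along $\Delta=0$. It suffices to know that the derivatives of $\theta_\varphi$ grow at most like negative powers of $|\Delta|$. Since $\chi$ is smooth over $\frC^{\rs}$ and $G$ is affine, a power of $\Delta$ times any coordinate vector field lifts to $G$. Integrating by parts, a large power of $\Delta\overline\Delta$ times $\theta_\varphi$ has integrable derivatives up to any given order. Sobolev's lemma gives the required bounds.
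\end{proof}

\begin{theorem}\label{th:poisson}
Th. C holds with the functions of Construction \ref{cons:Psi}. In it, $\xi$ runs over the rational points of the dual of $\frC$, and the sum over $i$ of the nonzero frequencies converges absolutely in $i$.
\end{theorem}
\begin{proof}
Let $a\in\frC(\cO_S)$ be elliptic. For number fields, $\Xi(s,a)$ is entire by hypothesis, and decays rapidly in vertical strips. For function fields, its poles have order at most $r$. They occur where $t$ or $qt$ is an $e$-th root of unity other than $1$, so they are cancelled by $\beta$.

Thus $\Xi\kappa$ has poles only at $s=0$ and $s=1$, each with residue $\Xi(1,a)$. It is odd under $s\mapsto1-s$, by \eqref{eq:FE}. Moving the contour from $(2)$ to $(-1)$ gives
\[
\Xi(1,a)=\frac1{2\pi\sqrt{-1}}\int_{(2)}\Xi(s,a)\kappa(s)\,ds,\qquad\text{that is,}\qquad \cL(1,a)=\sum_\frn z_\frn(a)\,w(|\frn|,a).
\]
By \eqref{eq:SOglobal}, we get $\SO_a(\varphi)=\sum_i\Psi_i(a)$.

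The supports of all $\Psi_i$ lie in one compact set, which contains finitely many rational points. At each of them $\sum_i|\Psi_i(a)|$ converges. This follows from \eqref{eq:decay} and the absolute convergence of $\cL(2,a)$. Similarly $\sum_i|\widehat\Psi_i(0)|$ converges, by \eqref{eq:D}. We add the non-elliptic points and apply Poisson summation to each $\Psi_i$. This gives the formula of Th. C, with
\[
R(\varphi)=\sum_i\widehat\Psi_i(0)-\Tr\mathbf 1(\varphi)=\int_{\frC(F_S)}\theta_\varphi(a)\bigl(\Omega(a)-1\bigr)\,da,
\]
where
\[
\Omega(a)=\sum_\frn\bar z_\frn w(|\frn|,a)=\frac1{2\pi\sqrt{-1}}\int_{(2)}\mathcal D(s)\,\cQ(a)^{(s-1)/2}\frac{L_S(s,a)}{L_S(1,a)}\kappa(s)\,ds .
\]
On the given contour, $\Omega(a)=O(\cQ(a)^{1/2})$. Move the contour to $\operatorname{Re}s=1-2\varepsilon>1/2$. We cross only the pole at $s=1$, whose residue is $\mathcal D(1)=1$. So $\Omega(a)=1+O(\cQ(a)^{-\varepsilon})$. Together these give $\Omega(a)-1=O(\min(1,|\Delta(a)|_S^{-\varepsilon}))$, with a constant independent of $\varphi_S$. The bound on $R(\varphi)$ follows.
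\end{proof}

\appendix

\section{Isometries between local fields}\label{s:app}

In this appendix, we prove the lemma used in Th. \ref{th:padic}.

\subsection{Risometries}
A {\em risometry} between balls in $K^r$, for a valued field $K$, is a bijection $\phi$ such that $|\phi(x)-\phi(y)-(x-y)|<|x-y|$ for $x\ne y$. We use the following case of the Riso-Equivalence Theorem and its corollary \cite[Sec. 3.1]{BH}.

Let $K$ be spherically complete of residue characteristic zero, in the Denef--Pas language. Let $\lambda$ be a map from $K^r$ to a product of residue field and value group sorts, definable without parameters. Then there is a map $\rho$ on closed balls, definable without parameters, such that $\rho(B)=\rho(B')$ if and only if there is a risometry $B\to B'$ preserving $\lambda$. It takes values in $\mathrm{RV}^{\mathrm{eq}}$, that is, in a definable quotient of a definable set in the residue field and the value group.

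\begin{lemma}\label{l:iso}
Fix finitely many polynomials in $\ZZ[x_1,\dots,x_r]$, and let $\lambda(a)$ be the tuple of their valuations and angular components at $a$. There is a bound $p_0$ with the following property. Let $F$ and $F'$ be local fields with chosen uniformizers and the same residue field $k$, of characteristic $>p_0$. Then there is an isometric bijection $\iota:\cO_F^r\to\cO_{F'}^r$ with $\lambda\circ\iota=\lambda$.
\end{lemma}
\begin{proof}
Suppose there is a sequence of counterexamples $(F_i,F_i')$ with residue characteristics tending to infinity. Their ultraproducts along a nonprincipal ultrafilter are elementarily equivalent to one Hahn series field $K$ \cite{Pas}. This field is spherically complete, so we have the map $\rho$.

Write $B(a,n)$ for the closed ball of valuative radius $n$ about $a$. It is the union of balls of radius $n+1$, its {\em children}. They are indexed by the angular coefficient $u\in k^r$ of order $n$ of the difference from $a$. The following statements hold in $K$.
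\begin{enumerate}
\item[(i)] If $\rho(B)=\rho(B')$, then $B$ and $B'$ have the same radius and $\lambda(B)=\lambda(B')$, and a translation of $k^r$ matches the values of $\rho$ on their children.
\item[(ii)] There is a tuple $\tau(a)$ of valuations and angular components of finitely many polynomials, with the following property. The value $\rho(B(a,n))$, the values of $\rho$ on the children, and the set $\lambda(B(a,n))$ are described in terms of $\tau(a)$ and $n$ by formulas in the residue field and the value group. The image of $\tau$ on the unit ball is described by such a formula too.
\end{enumerate}
Statement (i) holds because a risometry induces a translation on children, and restricts to risometries between them. Statement (ii) is quantifier elimination. Both are first-order, so they hold in both members of some pair $(F,F')=(F_i,F_i')$.

Let $B=B(a,n)$ be a ball in $\cO_F^r$. By (ii), there is $a''\in\cO_{F'}^r$ with $\tau(a'')=\tau(a)$. The ball $B(a'',n)$ has the same value of $\rho$ as $B$, the same values on children, and the same image under $\lambda$. Applying (i) in $F'$, we see that (i) also holds for a ball $B$ over $F$ and a ball $B'$ over $F'$. Taking $n=0$, we see that the two unit balls have the same value of $\rho$.

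By induction on the radius, we obtain an isomorphism between the two trees of balls that preserves $\rho$. It defines an isometric bijection $\iota$ with $\lambda(\iota(B))=\lambda(B)$ for every ball $B$. A polynomial that does not vanish at a point has constant valuation and angular component near it. Applying this to $\iota$ and to $\iota^{-1}$ gives $\lambda\circ\iota=\lambda$. This contradicts the choice of $(F,F')$.
\end{proof}

\end{document}
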